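# On the Riemann zeta-function and the divisor problem: the order of $R(T)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E^*(t)=E(t)-2\pi\Delta^*(t/2\pi)$ be Jutila's difference between the error terms in the mean square of $|\zeta(\frac12+it)|$ and in the modified divisor problem, and write $\int_0^TE^*(t)\,dt=3\pi T/4+R(T)$. We prove that
$$R(T)\ll_\varepsilon T^{23/36+\varepsilon},$$
which improves Ivić's exponent $593/912$. The proof rests on a new bound for sums of $d(n)e(X\sqrt n)$, obtained by decoupling on the space of affine lattices. The same bound gives $\Delta(x)\ll_\varepsilon x^{71/228+\varepsilon}$ in the Dirichlet divisor problem.

## 1. Introduction and statement of results

Let $d(n)$ be the divisor function and $\gamma$ Euler's constant. We are concerned with the error terms
$$\Delta(x)=\sum_{n\le x}d(n)-x(\log x+2\gamma-1),\tag{1.1}$$
$$E(T)=\int_0^T|\zeta(\tfrac12+it)|^2\,dt-T\Big(\log\frac T{2\pi}+2\gamma-1\Big).\tag{1.2}$$
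Jutila [15] compared $E(t)$ with the function $\Delta^*(x)=-\Delta(x)+2\Delta(2x)-\frac12\Delta(4x)$ by studying $E^*(t)=E(t)-2\pi\Delta^*(t/2\pi)$. Ivić [12] defined $R(T)$ by
$$\int_0^TE^*(t)\,dt=\frac{3\pi}4T+R(T)$$
and proved that
$$R(T)\ll_\varepsilon T^{593/912+\varepsilon},\qquad \tfrac{593}{912}=0.65021\ldots.\tag{1.3}$$
He also showed that $R(T)=\Omega(T^{1/2}\log^{3/2}T)$, and he conjectured (see also [13]) that
$$R(T)\ll_\varepsilon T^{1/2+\varepsilon}.\tag{1.4}$$
Throughout, $\varepsilon>0$ is arbitrarily small and $e(x)=\exp(2\pi ix)$.

We know of no published improvement of (1.3), but the related bounds for $\Delta(x)$ have advanced. The exponent $7/22$ of Iwaniec–Mozzochi [14] was lowered to $131/416$ by Huxley [10] and to $0.31448\ldots$ by Li–Yang [16]. In recent preprints Cen–Gao–Zhang–Zhang [4] obtained $209/670$ for the circle problem, and Wang [20] obtained $293/940=0.31170\ldots$ for both problems.

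The decisive terms in the series for $R(T)$ are those with $n\asymp T^{1/3}$. They amount to $T^{1/3}$ times a block of the Voronoï series. Thus an exponent $\vartheta$ for $\Delta(x)$ corresponds to $\frac13+\vartheta$ for $R(T)$, which is $0.6450\ldots$ with Wang's value. Our first result goes beyond this.

**THEOREM 1.** *We have*
$$R(T)\ll_\varepsilon T^{23/36+\varepsilon},\qquad \tfrac{23}{36}=0.63888\ldots.\tag{1.5}$$

The method also improves the exponent in the divisor problem.

**THEOREM 2.** *We have*
$$\Delta(x)\ll_\varepsilon x^{71/228+\varepsilon},\qquad \tfrac{71}{228}=0.31140\ldots.\tag{1.6}$$

Both theorems follow from the next one.

**THEOREM 3.** *Let $N\ge2$, $F\ge N^{3/2}$ and $N^{-1/4}\le\rho\le1$. Let $w$ be a smooth function, supported in a subinterval of $[1,2]$ of length $\rho$, with $w^{(j)}\ll_j\rho^{-j}$ for all $j\ge0$. Put*
$$S=\sum_nd(n)\,w\big(\sqrt{n/N}\big)\,e\big(F\sqrt{n/N}\big).$$
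*Then*
$$S\ll_\varepsilon N^{7/12+\varepsilon}F^{1/6}\rho^{1/2}\big(1+\rho N^2/F\big)^{5/24}.\tag{1.7}$$
*If $\rho=1$, then moreover*
$$S\ll_\varepsilon N^{7/12+\varepsilon}F^{1/6}.\tag{1.8}$$

The critical case for $R(T)$ is $F\asymp N^2$, where we obtain $N^{11/12+\varepsilon}$. Conjecture (1.4) corresponds to the bound $N^{1/2+\varepsilon}$ in this case. We can neither prove nor disprove it.

The idea of the proof is to regard $S$ as one value of a function on the five-dimensional space of affine lattices. On every arc of the hyperbola, however short, four directions in this space produce the frequencies $(1,t,t^2,t^3)$. Decoupling and the invariance of Haar measure then give square-root cancellation in a weighted twelfth moment. The fifth direction is the symmetry group of the hyperbola. Averaging along it, much as one averages over shifts in Vinogradov's method, turns the moment into a pointwise bound. No second spacing problem arises.

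Several ingredients are borrowed. The main one is the decoupling theorem of Bourgain–Demeter–Guth [2]. Decoupling and related estimates were used within the Bombieri–Iwaniec method in [3], [16], [4] and [20]. Iteration in small steps, on which the phase can be linearized, goes back to Pramanik–Seeger [17] and Beltran–Hickman–Sogge [1]. Our weights imitate the refined decoupling of Guth–Iosevich–Ou–Wang [7]. Affine lattices were applied to the sequence $\sqrt n$ by Elkies–McMullen [5].

## 2. The necessary lemmas

The first lemma is formula (3.1) of [12]. It combines results of Hafner–Ivić [8] and of Voronoï.

**LEMMA 1.** *We have*
$$R(T)=\frac12\Big(\frac{2T}\pi\Big)^{3/4}\sum_{n\le T}\frac{(-1)^nd(n)}{n^{5/4}}\Big\{e_2(T,n)\sin f(T,n)-\sin\big(2\sqrt{2\pi nT}-\tfrac\pi4\big)\Big\}+O(T^{1/2}\log T),$$
*where $e_2(T,n)=1+O(n/T)$ and*
$$f(T,n)=2T\operatorname{arsinh}\sqrt{\pi n/(2T)}+\sqrt{2\pi nT+\pi^2n^2}-\tfrac\pi4 .$$

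**LEMMA 2** (see [11, Chapter 3]). *For $1\ll M\ll x$ we have*
$$\Delta(x)=\frac{x^{1/4}}{\pi\sqrt2}\sum_{n\le M}\frac{d(n)}{n^{3/4}}\cos\big(4\pi\sqrt{nx}-\tfrac\pi4\big)+O_\varepsilon(x^{1/2+\varepsilon}M^{-1/2}).$$

Next come van der Corput's third derivative test [19, Theorem 5.11] and the case $k=6$ of Heath-Brown's estimate [9, Theorem 1].

**LEMMA 3.** *Let $f$ be real and smooth on an interval $I$ of length at most $B$, where $B\ge1$. If $|f'''|\asymp\lambda$ on $I$, then*
$$\sum_{n\in I}e(f(n))\ll B\lambda^{1/6}+B^{1/2}\lambda^{-1/6}.\tag{2.1}$$
*If $|f^{(6)}|\asymp\lambda$ on $I$, then*
$$\sum_{n\in I}e(f(n))\ll_\varepsilon B^{1+\varepsilon}\big(\lambda^{1/30}+B^{-1/30}+B^{-1/15}\lambda^{-1/90}\big).\tag{2.2}$$

The following is the decoupling theorem of [2] for the twisted cubic; see [6] for its formulation in terms of Fourier supports. The constant $C$ is accommodated by splitting the indices into $O_C(1)$ residue classes.

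**LEMMA 4.** *Let $C\ge1$, and let $J\ge2$ be an integer. For $0\le i<J$ let $\Phi_i$ be a Schwartz function on $\mathbb R^3$ whose Fourier transform is supported within distance $CJ^{-3}$ of the arc $\{(t,t^2,t^3):|t-i/J|\le C/J\}$. Then*
$$\Big\|\sum_i\Phi_i\Big\|_{12}\ll_{C,\varepsilon}J^\varepsilon\Big(\sum_i\|\Phi_i\|_{12}^2\Big)^{1/2}.$$

Let $G$ be the group of pairs $(g,\xi)$, where $g\in SL_2(\mathbb R)$ and $\xi\in\mathbb R^2$ is a column, with the law $(g,\xi)(g',\xi')=(gg',\xi+g\xi')$. Let $\Gamma$ be the subgroup of pairs with integer entries, and put $\mathcal X=\Gamma\backslash G$. The measure $dg\,d\xi$ induces a probability measure on $\mathcal X$ that is invariant under right translation by $G$. For a function $W$ of a row vector $z\in\mathbb R^2$, and $h=(g,\xi)\in G$, put
$$(hW)(z)=e(z\xi)W(zg),\qquad \Theta_W(h)=\sum_{0\ne v\in\mathbb Z^2}(hW)(v).$$
Then $\Theta_W$ is a function on $\mathcal X$, and $\Theta_W(xh)=\Theta_{hW}(x)$.

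**LEMMA 5.** *If $W$ is continuous with compact support, then $\int_{\mathcal X}|\Theta_W|^2=\int_{\mathbb R^2}|W|^2$.*

**Proof.** Integration over $\xi\in\mathbb R^2/\mathbb Z^2$ gives $\sum_{v\ne0}|W(vg)|^2$. Now apply Siegel's mean value theorem [18]. ∎

**LEMMA 6.** *For $D\ge1$ we have*
$$\sum_{0<|mk|\le D}\gcd(m,k)\,|mk|^{-1/2}\ll D^{1/2}\log^2(2D).$$

**Proof.** The terms with $\gcd(m,k)=q$ contribute $\ll\sum_{n\le D/q^2}d(n)n^{-1/2}\ll q^{-1}D^{1/2}\log(2D)$. Sum over $q\le D^{1/2}$. ∎

## 3. Proof of Theorem 1

Fix a smooth function $w_0\ge0$, supported in $[1,2]$, such that $\sum_Nw_0(\sqrt{u/N})=1$ for $u>0$, where $N$ runs over the numbers $2^j$, $j\in\mathbb Z$. Insert this partition into Lemma 1.

The blocks with $N>T^{4/9}$ contribute trivially $O(T^{3/4-1/9}\log T)=O(T^{23/36}\log T)$. In the remaining blocks we may replace $e_2(T,n)$ by $1$, at a total cost of $O(T^{1/2})$. For such a block put
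$$r=\sqrt{n/N},\qquad F=\sqrt{2NT/\pi},\qquad P=N^{3/2}T^{-1/2}\asymp N^2/F.$$
Then $F\gg N^{13/8}$ and $P\le N^{3/8}$. Expanding $f(T,n)$ in powers of $\sqrt{n/T}$ gives
$$f(T,n)=2\pi\big(Fr+\varphi(r)\big)-\tfrac\pi4,\qquad \varphi^{(j)}(r)\ll_jP\quad(1\le r\le2,\ j\ge0).$$
The block is therefore bounded by a constant multiple of
$$T^{3/4}N^{-5/4}\Big|\sum_n(-1)^nd(n)\,w_0(r)r^{-5/2}\big(e(\varphi(r))-1\big)e(Fr)\Big|.\tag{3.1}$$

Blocks with bounded $N$ are $O(T^{1/4})$. For the others we use the identity
$$(-1)^nd(n)=-d(n)+4d(n/2)-2d(n/4),$$
where $d$ vanishes at non-integers. It lets us apply (1.7) with the factor $(-1)^n$ present, by using that bound for $N$, $N/2$ and $N/4$. Note also that
$$T^{3/4}N^{-5/4}\cdot N^{7/12}F^{1/6}\asymp T^{23/36}P^{-7/18}.\tag{3.2}$$

Suppose first that $P\le1$. The function $P^{-1}w_0(r)r^{-5/2}(e(\varphi(r))-1)$ has bounded derivatives. By (1.7) with $\rho=1$ and by (3.2), the expression (3.1) is $\ll T^{23/36+\varepsilon}P^{11/18}$.

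Suppose now that $P>1$. Put $\rho=P^{-1/2}$, so that $\rho\ge N^{-3/16}$. Split $w_0$ smoothly into $O(1/\rho)$ pieces, each supported in an interval $[r_0,r_0+\rho]$. On such an interval
$$\varphi(r)=\varphi(r_0)+\varphi'(r_0)(r-r_0)+\varphi_1(r),\qquad \varphi_1^{(j)}(r)\ll_j\rho^{-j}\quad(j\ge0),$$
because $P\rho^2=1$. We absorb $e(\varphi_1)$ into the weight and replace $F$ by $F+\varphi'(r_0)\asymp F$. The term $-1$ in (3.1) is treated in the same way, with $\varphi=0$. By (1.7) and (3.2), the expression (3.1) is
$$\ll T^{23/36+\varepsilon}P^{-7/18}\rho^{-1/2}(\rho P)^{5/24}=T^{23/36+\varepsilon}P^{-5/144}.$$

In both cases the block is $O(T^{23/36+\varepsilon})$. Summing over the $O(\log T)$ blocks proves (1.5). ∎

## 4. Proof of Theorem 2

Let $N_0$ be the largest power of $2$ not exceeding $x^{2/5}$. The function $V(u)=\sum_{N\le N_0}w_0(\sqrt{u/N})$ equals $1$ for $0<u\le2N_0$ and vanishes for $u\ge4N_0$. Integrating Lemma 2 against $-V'(M)\,dM$ gives
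$$\Delta(x)\ll x^{3/10+\varepsilon}+\sum_{N\le N_0}x^{1/4}N^{-3/4}|S_N|.$$
Here $S_N$ is the sum of Theorem 3 with $w(r)=w_0(r)r^{-3/2}$, $\rho=1$ and $F=2\sqrt{Nx}\ge N^{7/4}$.

If $N\ge x^{5/19}$, then (1.8) gives
$$x^{1/4}N^{-3/4}S_N\ll x^{1/3+\varepsilon}N^{-1/12}\le x^{71/228+\varepsilon}.$$

If $N<x^{5/19}$, then $F\ge N^{12/5}$. Write $n=ab$. By symmetry it suffices to consider $a\le b$, so that $B=N/a\gg N^{1/2}$. Partial summation and (2.2), with $\lambda=FB^{-6}$, bound the sum over $b$ by
$$B^{1+\varepsilon}\big((F/B^6)^{1/30}+B^{-1/30}+F^{-1/90}\big)\ll B^{1+\varepsilon}\big((F/N^3)^{1/30}+N^{-1/60}\big).$$
Summing over $a$, we obtain
$$x^{1/4}N^{-3/4}S_N\ll x^\varepsilon\big(x^{4/15}N^{1/6}+x^{1/4}N^{7/30}\big)\ll x^{71/228+\varepsilon}.$$
This proves (1.6). ∎

## 5. Proof of Theorem 3

**Step 1. Preparation.** Trivially $S\ll\rho N^{1+\varepsilon}$, so we may assume that $F\le N^{5/2}$ and that $N$ is large. Fix a small $\eta>0$ and put $J=[N^\eta]$. Implied constants may depend on $\eta$. We write $A\lesssim B$ if $A\ll J^CB$ with an absolute constant $C$. In particular, logarithms and divisor functions are $\lesssim1$.

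Cut $w$ smoothly into $O(J^3)$ pieces supported in intervals $[r_0,r_0+\rho J^{-3}]$. For each piece replace $N$ and $F$ by $r_0^2N$ and $r_0F$, and rename $\rho J^{-3}$ as $\rho$. We may thus assume that
$$\operatorname{supp}w\subset[1,1+\rho],\quad w^{(j)}\ll_j\rho^{-j},\quad N^{-1/4}J^{-3}\ll\rho\le J^{-3},\quad N^{3/2}\ll F\ll N^{5/2}.$$

Put $L=\sqrt N$. In the positive quadrant write $z=Lr(\mathrm e^{s},\mathrm e^{-s})$. Let $W(z)=w(r)e(Fr)$ there, and $W=0$ elsewhere. Then $S=\sum_{v\in\mathbb Z^2}W(v)$.

Let $\delta_\nu=J^{-2-\nu}$, and let $K$ be the largest integer with $F\delta_K^2\ge J^8/\rho$. Put $\delta_*=\delta_K$, $\lambda_*=F\delta_*^2$ and $Y=J^4$. Then
$$1\le K\le C/\eta,\qquad Y^2/\rho\le\lambda_*<J^{10}/\rho,\qquad \delta_*^2N=o(1),\qquad \delta_*\le\rho,\tag{5.1}$$
with an absolute constant $C$.

An *arc of level* $\nu$, for $0\le\nu\le K$, is an interval $[j\delta_\nu,(j+1)\delta_\nu]$ with $j\in\mathbb Z$ that is contained in $\tau_0=[0,\delta_0]$. An arc of level $\nu<K$ contains $J$ arcs of level $\nu+1$, its *children*. The letter $\theta$ always denotes an arc of level $K$, and $c_\theta$ is its left endpoint.

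Fix a smooth $\beta\ge0$, supported in $[-1,1]$, with $\sum_{j\in\mathbb Z}\beta(u-j)=1$. Put
$$W_\theta(z)=W(z)\,\beta\big((s-c_\theta)/\delta_*\big),\qquad W_\tau=\sum_{\theta\subset\tau}W_\theta,\qquad \Theta_\tau=\Theta_{W_\tau}.$$
The matrix $a_\sigma=\operatorname{diag}(\mathrm e^{-\sigma},\mathrm e^{\sigma})$, which we identify with $(a_\sigma,0)\in G$, maps $(r,s)$ to $(r,s-\sigma)$. Since $\int\beta=1$, we have
$$S=\delta_0^{-1}\int_{-\infty}^\infty\Theta_{\tau_0}(a_\sigma)\,d\sigma.\tag{5.2}$$

Put $H=J^{15}/\rho$ and $\sigma_0=\log(L/H)$. The part of (5.2) with $\sigma<-\sigma_0$ is the sum of $W(a,b)$ against a monotone function of $s$ with values in $[0,1]$, which vanishes unless $a\ll H$. For fixed $a$, the variable $b\asymp N/a$ runs over an interval of length $O(\rho N/a)$, and the third derivative of the phase is $\asymp F(a/N)^3$. By partial summation and (2.1), this part is
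$$\ll\sum_{a\ll H}\big(\rho(N/a)^{1/2}F^{1/6}+\rho^{1/2}(N/a)F^{-1/6}\big)\lesssim\rho^{1/2}N^{1/2}F^{1/6}.$$
The part with $\sigma>\sigma_0$ is symmetric. Hence, by Hölder's inequality,
$$S\lesssim\rho^{1/2}N^{1/2}F^{1/6}+\sup_I\Big(\int_I|\Theta_{\tau_0}(a_\sigma)|^{12}\,d\sigma\Big)^{1/12},\tag{5.3}$$
where $I$ runs over the subintervals of $[-\sigma_0,\sigma_0]$ of a small fixed length.

**Step 2. Perturbations adapted to an arc.** For an arc $\tau=[c,c+\delta]$ put $\lambda=F\delta^2\ge\lambda_*$ and
$$p=p_\tau=r\cosh(s-c),\qquad t=t_\tau=\delta^{-1}r\sinh(s-c).$$
These are linear forms in $z$. We have
$$Fr=Fp-\lambda\psi,\qquad \psi=\psi_\tau=\frac{t^2}{p+\sqrt{p^2-\delta^2t^2}}.$$
For $p\asymp1$ and $t\ll1$, the function $\psi-t^2/(2p)$ and its derivatives are $O(\delta^2)$.

Let $Q=[-Y,Y]^4$. For $y=(y_0,y_1,y_2,y_3)\in Q$ define $h_\tau(y)=(g,\xi)\in G$ as follows. The map $z\mapsto zg$ is
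$$(p,t)\mapsto\Big(\alpha p+\frac{2y_3}\lambda t,\ \frac t\alpha\Big),\qquad \alpha=1+\frac{2y_2}{3\lambda},$$
and $\xi$ is determined by
$$z\xi=Fp(z)-Fp(zg)+y_0p(z)+y_1t(z).$$
Thus $h_\tau(0)$ is the identity. For $\theta\subset\tau$ we have
$$(h_\tau(y)W_\theta)(z)=e\big(Fp+y_0p+y_1t-\lambda\psi(zg)\big)\,w\big(r(zg)\big)\,\beta\Big(\frac{s(zg)-c_\theta}{\delta_*}\Big).\tag{5.4}$$

The map $g$ moves a bounded point $(p,t)$ by $O(Y/\lambda)=O(\rho/Y)$. So (5.4) vanishes for all $y\in Q$ unless
$$p=1+O(J^{-3}),\qquad t=(c_\theta-c)/\delta+O(\delta_*/\delta+J^{-3}).\tag{5.5}$$
For such $z$, the gradient in $y$ of the phase in (5.4), taken at $y=0$, is
$$\omega(z)=\Big(p,\ t,\ \tfrac23\big(t\,\partial_t\psi-p\,\partial_p\psi\big),\ -2t\,\partial_p\psi\Big)=(1,t,t^2,t^3)+O(J^{-3}).\tag{5.6}$$

We claim that, for $y\in Q$ and every multi-index $j$,
$$(h_\tau(y)W_\theta)(z)=e(y\cdot\omega(z))A(y),\qquad \partial^jA(y)\ll_jY^{-|j|}.\tag{5.7}$$
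Indeed, after $y\cdot\omega(z)$ is subtracted, the phase has first derivatives $O(Y/\lambda)$, and derivatives $O(\lambda^{1-|j|})$ of order $|j|\ge2$. The derivatives of the factor $w$ are $O((\rho\lambda)^{-|j|})$. Those of the factor $\beta$ are $O((\delta/(\delta_*\lambda))^{|j|})$, and
$$\frac{\delta}{\delta_*\lambda}=\frac1{F\delta\delta_*}\le\frac1{\lambda_*}.\tag{5.8}$$
Since $\lambda\ge\lambda_*\ge Y^2/\rho$, the claim follows.

We also need to control products. Let $\mathcal H_\theta$ be the set of products of at most $2K+1$ elements $h_\tau(y)^{\pm1}$ with $\tau\supset\theta$ and $y\in Q$. For $h=(g,\xi)\in G$ put
$$\ell_h(z)=z\xi+Fp_\theta(zg)-Fp_\theta(z).$$
We claim that for $h\in\mathcal H_\theta$, in the coordinates $(p_\theta,t_\theta)$,
$$g=\mathrm{Id}+O(Y/\lambda_*),\qquad\text{and $\ell_h$ has coefficients $O(Y)$.}\tag{5.9}$$

Since $\ell_{hh'}(z)=\ell_h(z)+\ell_{h'}(zg)$, it suffices to consider $h=h_\tau(y)$. With $u=c_\theta-c\in[0,\delta]$ we have
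$$p_\theta=p_\tau\cosh u-\delta t_\tau\sinh u,\qquad \delta_*t_\theta=\delta t_\tau\cosh u-p_\tau\sinh u.$$
Hence $p_\tau$ and $t_\tau$ are combinations of $p_\theta,t_\theta$ with bounded coefficients. Conversely, $p_\theta-p_\tau$ and $t_\theta$ are combinations of $p_\tau,t_\tau$ with coefficients $O(\delta^2)$ and $O(\delta/\delta_*)$ respectively.

Now $g$ changes $p_\tau$ and $t_\tau$ by forms with coefficients $O(Y/\lambda)$. So it changes $p_\theta$ and $t_\theta$ by forms with coefficients $O(Y/\lambda_*)$, by (5.8). It changes $F(p_\theta-p_\tau)$ by a form with coefficients $O(Y)$, and $\ell_h$ equals this last change plus $y_0p_\tau+y_1t_\tau$. This proves (5.9).

In particular, for $h\in\mathcal H_\theta$,
$$hW_\theta\ \text{ is supported in }\ |r-1|\le2\rho,\quad |s-c_\theta|\le2\delta_*.\tag{5.10}$$

**Step 3. A weighted twelfth moment.** Call $x=(g,\xi)\in\mathcal X$ *regular* if $|vg|\ge N^{-2}$ for all non-zero $v\in\mathbb Z^2$. Put $M_\theta(x)=|\Theta_\theta(x)|^2+N^{-2}$ if $x$ is regular, and $M_\theta(x)=\infty$ otherwise. For an arc $\tau$ with children $\tau'$ define recursively
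$$M_\tau(x)=\sum_{\tau'}\sup_{y,y'\in Q}M_{\tau'}\big(xh_\tau(y)^{-1}h_\tau(y')\big).$$
These functions are lower semicontinuous, hence measurable. For every arc put
$$\mathcal I_\tau=\int_{\mathcal X}|\Theta_\tau|^{12}M_\tau^{-5}.$$
We shall prove that
$$\mathcal I_\tau\ll J^\eta\sum_{\tau'}\mathcal I_{\tau'}+N^{-100}.\tag{5.11}$$

Fix $x\in\mathcal X$, and put $\mu_{\tau'}=\sup_{y\in Q}M_{\tau'}(xh_\tau(y))$ and $\mu=\sum_{\tau'}\mu_{\tau'}$. For $u\in[-Y,Y]^3$ let $x_u=xh_\tau(0,u_1,u_2,u_3)$. By the definitions,
$$M_\tau(x_u)\ge\mu\ge N^{-2},\qquad M_{\tau'}(x_u)\le\mu_{\tau'}.\tag{5.12}$$
Let $\chi\ge0$ be a fixed smooth function supported in $[-1,1]^3$ with $\chi(0)=1$, and put
$$\Phi_{\tau'}(u)=\chi(u/Y)\,\Theta_{\tau'}(x_u).$$

Suppose that $\mu<\infty$. Then $x=(g,\xi)$ is regular, so there are $O(N^5)$ vectors $v$ with $|vg|\ll L$. Thus $\Phi_{\tau'}$ is a sum of $O(N^7)$ terms, indexed by $v$ and $\theta$. By (5.7) with $z=vg$, each term has Fourier transform
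$$\ll_jY^3(1+Y|\zeta-\omega'|)^{-j}$$
for every $j$, where $\omega'$ consists of the last three coordinates of $\omega(vg)$. Since $YJ^{-3}=J\gg N^\eta$, cutting this transform off smoothly to $|\zeta-\omega'|\le J^{-3}$ changes the term by $O(N^{-100})$, both in $L^{12}$ and in $L^\infty$.

By (5.5) and (5.6), the truncated functions satisfy the hypothesis of Lemma 4, with the children numbered from left to right. That lemma and Hölder's inequality give
$$\Big\|\sum_{\tau'}\Phi_{\tau'}\Big\|_{12}^{12}\ll J^\eta\Big(\sum_{\tau'}\|\Phi_{\tau'}\|_{12}^2\Big)^6+N^{-200}\le J^\eta\mu^5\sum_{\tau'}\mu_{\tau'}^{-5}\|\Phi_{\tau'}\|_{12}^{12}+N^{-200}.$$
Dividing by $\mu^5$ and using (5.12), we obtain
$$\int\chi^{12}\Big(\frac uY\Big)\frac{|\Theta_\tau(x_u)|^{12}}{M_\tau(x_u)^5}\,du\ll J^\eta\sum_{\tau'}\int\chi^{12}\Big(\frac uY\Big)\frac{|\Theta_{\tau'}(x_u)|^{12}}{M_{\tau'}(x_u)^5}\,du+N^{-100}.$$
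This also holds if $\mu=\infty$, since the left side then vanishes. Now integrate over $x\in\mathcal X$. For each $u$ the map $x\mapsto x_u$ preserves the measure, and (5.11) follows.

By Lemma 5,
$$\mathcal I_\theta\le\int_{\mathcal X}|\Theta_\theta|^2=\int_{\mathbb R^2}|W_\theta|^2\ll\rho\delta_*N.$$
We iterate (5.11) $K$ times. Since $K\eta\le C$, this gives
$$\mathcal I_{\tau_0}\lesssim\rho N.\tag{5.13}$$

**Step 4. From the moment to the sum $S$.** Write $h(y)=h_{\tau_0}(y)$ and let $\sigma\in I$. Multiply $\Theta_{\tau_0}(a_\sigma h(y))$ by a smooth cut-off to $Q$ that equals $1$ at $y=0$. By (5.6), (5.7) and the truncation used in Step 3, the result differs negligibly from a function on $\mathbb R^4$ with Fourier support in a fixed ball. For such a function the $L^\infty$ norm is bounded by a constant times the $L^{12}$ norm. Hence
$$|\Theta_{\tau_0}(a_\sigma)|^{12}\ll\int_Q|\Theta_{\tau_0}(a_\sigma h(y))|^{12}\,dy+1.\tag{5.14}$$

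Next we show that, for every measurable $\Psi\ge0$ on $\mathcal X$,
$$\int_I\int_Q\Psi(a_\sigma h(y))\,dy\,d\sigma\lesssim NF^2\int_{\mathcal X}\Psi.\tag{5.15}$$
Write $a_\sigma h(y)=(a_\sigma g,a_\sigma\xi)$, and fix $\sigma,y_2,y_3$. The affine map $(y_0,y_1)\mapsto a_\sigma\xi$ has Jacobian $1/(2N\delta_0)$. Its image has diameter $\ll\mathrm e^{|\sigma|}Y/(L\delta_0)\lesssim1$. So the integral over $y_0,y_1$ is
$$\lesssim N\int_{\mathbb R^2/\mathbb Z^2}\Psi(a_\sigma g,\xi')\,d\xi'.$$

In the coordinates $(z_1+z_2,z_1-z_2)$, the matrix $g$ is triangular, with diagonal entries $\alpha^{\pm1}$ and off-diagonal entry $\kappa=2y_3/(F\delta_0^3)$. Thus $g=\mathrm{Id}+O(J^{10}/F)$ and $dy_2\,dy_3\ll F^2\,d\alpha\,d\kappa$. In the same coordinates $a_\sigma$ is a hyperbolic rotation, so the group $\{a_\sigma\}$ is transversal to the triangular group. Therefore $(\sigma,\alpha,\kappa)\mapsto a_\sigma g$ is a coordinate system for $\sigma\in I$, in which Haar measure is $\asymp d\sigma\,d\alpha\,d\kappa$. By left invariance this is uniform in the position of $I$.

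These matrices are distinct modulo $SL_2(\mathbb Z)$. Indeed, the matrix $a_\sigma gg'^{-1}a_{-\sigma'}$ has diagonal entries close to $1$ and off-diagonal entries $O(NJ^{10}/F)=o(1)$. If it is integral, it is the identity. This proves (5.15).

For $(g,\xi)\in\mathcal H_\theta$, (5.9) shows that $g$ has norm $\ll\delta_*^{-1}\ll N^{5/4}$. Also $a_\sigma$ has norm at most $L$. So all the points $a_\sigma h$ with $h\in\mathcal H_\theta$ are regular. Unwinding the definition of $M_{\tau_0}$, we find that $M_{\tau_0}(a_\sigma h(y))\le\mathcal M$, where
$$\mathcal M=1+\sup_{|\sigma|\le\sigma_0}\sum_\theta\sup_{h\in\mathcal H_\theta}|\Theta_\theta(a_\sigma h)|^2.$$
We apply (5.15) to $\Psi=|\Theta_{\tau_0}|^{12}M_{\tau_0}^{-5}$ and combine it with (5.3), (5.13) and (5.14). This gives
$$S\lesssim\rho^{1/2}N^{1/2}F^{1/6}+\big(NF^2\cdot\rho N\cdot\mathcal M^5\big)^{1/12}.\tag{5.16}$$
It remains to estimate $\mathcal M$.

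**Step 5. Proof of (1.7).** By (5.10), $\mathcal M-1$ is bounded by a constant times the number of pairs of lattice points $(a,b)$, $(a',b')$ with
$$|r-1|\le2\rho,\quad |r'-1|\le2\rho,\quad |s-s'|\le4\delta_*,\quad \min(a,b)\gg H.$$
Put $m=a'-a$, $k=b'-b$ and $D=ak-bm$. Then
$$D=2Nrr'\sinh(s-s')\ll\delta_*N.$$
Since $\delta_*\le\rho$, we also have $m\ll\rho a$ and $k\ll\rho b$, so that $mk\ll\rho^2N$.

There are $\lesssim\rho N$ points $(a,b)$. If $m=0$, then $k\ll\delta_*N/H\le\rho\delta_*N$, and the case $k=0$ is symmetric. So the number of pairs with $mk=0$ is $\lesssim\rho N(1+\rho\delta_*N)$.

Suppose that $mk\ne0$, and put $l=ak+bm$. Then
$$l^2=D^2+4mk\,ab.$$
As $D^2=o(N)$ by (5.1), we must have $mk>0$. Fix $m$ and $k$, and let $q=\gcd(m,k)$. There are $O(1+\delta_*N/q)$ values of $D$. Given $D$, the number $l$ determines $(a,b)$, and it lies in a single residue class modulo $2mk/q$. Since $ab=N(1+O(\rho))$, the number $|l|$ lies in an interval of length $O(\rho\sqrt{mkN})$. The number of values of $l$ is therefore
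$$\ll1+\rho q\sqrt{N/(mk)}\ll\rho q\sqrt{N/(mk)}.$$
By Lemma 6, the number of pairs with $mk\ne0$ is
$$\ll\sum_{0<mk\ll\rho^2N}(q+\delta_*N)\,\rho\sqrt{N/(mk)}\lesssim\rho^2N(1+\delta_*N).$$

Since $\delta_*\lesssim(\rho F)^{-1/2}$, we conclude that
$$\mathcal M\lesssim\rho N\big(1+\rho N^2/F\big)^{1/2}.$$
Inserting this in (5.16) and taking $\eta$ small in terms of $\varepsilon$, we obtain (1.7).

**Step 6. Proof of (1.8).** For $F\gg N^2$ this follows from (1.7). So we may assume that $F\ll N^2$. After the reduction in Step 1 we have $\rho=J^{-3}$. Hence $\lambda_*<J^{13}$, $H=J^{18}$ and $F^{-1}\le\delta_*^2\lesssim F^{-1}$. By (5.16) it suffices to prove that $\mathcal M\lesssim N$.

For $h\in\mathcal H_\theta$, (5.9) shows that
$$hW_\theta=e(Fp_\theta)A(p_\theta,t_\theta),$$
where $A$ has bounded support and $\partial^jA\ll_jJ^{13|j|}$. Put $c=\sigma+c_\theta$. For fixed $\sigma$ these numbers are $\delta_*$-spaced, and $L\mathrm e^{\pm c}\gg H$. For $k\in\mathbb Z^2$ put
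$$U_c(k)=L(k_1\mathrm e^c+k_2\mathrm e^{-c}),\qquad V_c(k)=L(k_1\mathrm e^c-k_2\mathrm e^{-c}).$$
Poisson summation gives
$$\Theta_\theta(a_\sigma h)=2N\delta_*\sum_{k\in\mathbb Z^2}\widehat A\big(U_c(k)-F,\ \delta_*V_c(k)\big)\ll N\delta_*n_c+N^{-10}.$$
Here, with $Z=J^{14}$, the number $n_c$ counts those $k$ for which $|U_c(k)-F|\le Z$ and $|V_c(k)|\le Z/\delta_*$. So we must show that
$$\sum_cn_c^2\lesssim F/N.\tag{5.17}$$

If $k$ is counted by $n_c$, then $k_1,k_2>0$ and
$$4Nk_1k_2=U_c^2-V_c^2=F^2+O(Z^2F).$$
By the divisor bound there are $\lesssim F/N$ such $k$ in all. For each of them $V_c(k)=2L\sqrt{k_1k_2}\sinh(c-c_k)$ with some $c_k$, and $L\sqrt{k_1k_2}\asymp F$. Hence $k$ is counted for $O(Z)$ values of $c$, and
$$\sum_cn_c\lesssim F/N.\tag{5.18}$$

Let $n_c'$ count the non-zero $m\in\mathbb Z^2$ with $|U_c(m)|\le2Z$ and $|V_c(m)|\le2Z/\delta_*$. Taking differences gives $n_c\le1+n_c'$, whence
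$$n_c^2\le n_c+4(n_c')^2.$$
Since $L\mathrm e^{\pm c}\gg J^4Z$, every $m$ counted by $n_c'$ satisfies
$$m_1m_2<0,\qquad L|m_1|\mathrm e^c\asymp|V_c(m)|,\qquad |m_1m_2|\le V_c(m)^2/(4N)\lesssim F/N.$$
Moreover $U_c(m)=\pm2L|m_1m_2|^{1/2}\sinh(c-c_m)$ with some $c_m$. So a given $m$ is counted for $\lesssim(F/N)^{1/2}|m_1m_2|^{-1/2}$ values of $c$.

Suppose that $m$ and $m'$ are counted for the same $c$, with $|V_c(m')|\le|V_c(m)|$. Then $m_1'\ll|m_1|$, and
$$|m_1m_2'-m_2m_1'|=\frac{|U_c(m)V_c(m')-U_c(m')V_c(m)|}{2N}\lesssim\frac{F^{1/2}}N\ll1.$$
Given $m$, each value of this determinant fixes $m_1'$ modulo $|m_1|/\gcd(m_1,m_2)$, and $m_1'$ then determines $m_2'$. So there are $\lesssim\gcd(m_1,m_2)$ choices of $m'$. By Lemma 6,
$$\sum_c(n_c')^2\lesssim\Big(\frac FN\Big)^{1/2}\sum_{0<|m_1m_2|\lesssim F/N}\frac{\gcd(m_1,m_2)}{|m_1m_2|^{1/2}}\lesssim\frac FN.$$
Together with (5.18) this proves (5.17). Hence $\mathcal M\lesssim N$, and (1.8) follows. ∎

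## References

[1] D. Beltran, J. Hickman and C. D. Sogge, Variable coefficient Wolff-type inequalities and sharp local smoothing estimates for wave equations on manifolds, Anal. PDE **13** (2020), 403–433.

[2] J. Bourgain, C. Demeter and L. Guth, Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three, Ann. of Math. **184** (2016), 633–682.

[3] J. Bourgain and N. Watt, Decoupling for perturbed cones and the mean square of $|\zeta(\frac12+it)|$, Int. Math. Res. Not. (2018), 5219–5296.

[4] X. Cen, X. Gao, C. Zhang and J. Zhang, A new bound for the Gauss circle problem, arXiv:2610.21730.

[5] N. D. Elkies and C. T. McMullen, Gaps in $\sqrt n$ mod 1 and ergodic theory, Duke Math. J. **123** (2004), 95–139.

[6] S. Guo, Z. K. Li, P.-L. Yung and P. Zorin-Kranich, A short proof of $\ell^2$ decoupling for the moment curve, Amer. J. Math. **143** (2021), 1983–1998.

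[7] L. Guth, A. Iosevich, Y. Ou and H. Wang, On Falconer's distance set problem in the plane, Invent. Math. **219** (2020), 779–830.

[8] J. L. Hafner and A. Ivić, On the mean-square of the Riemann zeta-function on the critical line, J. Number Theory **32** (1989), 151–191.

[9] D. R. Heath-Brown, A new $k$th derivative estimate for exponential sums via Vinogradov's mean value, Proc. Steklov Inst. Math. **296** (2017), 88–103.

[10] M. N. Huxley, Exponential sums and lattice points III, Proc. London Math. Soc. **87** (2003), 591–609.

[11] A. Ivić, *The Riemann zeta-function*, Wiley, New York, 1985.

[12] A. Ivić, On the Riemann zeta-function and the divisor problem III, Annales Univ. Sci. Budapest. Sect. Comp. **29** (2008), 3–23; arXiv:math/0610539.

[13] A. Ivić, On some mean square estimates for the zeta-function in short intervals, arXiv:1212.0660.

[14] H. Iwaniec and C. J. Mozzochi, On the divisor and circle problems, J. Number Theory **29** (1988), 60–93.

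[15] M. Jutila, Riemann's zeta-function and the divisor problem, Ark. Mat. **21** (1983), 75–96.

[16] X. Li and X. Yang, An improvement on Gauss's circle problem and Dirichlet's divisor problem, arXiv:2308.14859.

[17] M. Pramanik and A. Seeger, $L^p$ regularity of averages over curves and bounds for associated maximal operators, Amer. J. Math. **129** (2007), 61–103.

[18] C. L. Siegel, A mean value theorem in geometry of numbers, Ann. of Math. **46** (1945), 340–347.

[19] E. C. Titchmarsh, *The theory of the Riemann zeta-function*, 2nd ed., Clarendon Press, Oxford, 1986.

[20] X. Wang, Small cap decoupling, exponential sums and lattice points, arXiv:2611.41762.
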